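\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\CH}{{\rm CH}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Franchetta and Mumford theorems without locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the cycles attached to projective quasi-smooth families of dimension $d$, and to their fibered powers, that are compatible with base change. No locality or additivity is assumed. Classes on the base are polynomials in the $\kappa$-classes. Cycles on powers form a free module over the ring of these classes, with a basis given by diagonals and Chern classes. These are analogues, in the Chow ring and in every dimension, of the conjectures of Mumford and Franchetta. We also prove versions for ordinary local complete intersections. The local case is Voisin's conjecture on universally defined cycles.
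\end{abstract}

\section{Introduction}

The only line bundles on the generic curve are the powers of the canonical bundle, as Franchetta predicted (see \cite{harer}, \cite{mestrano}). In higher codimension, Mumford's conjecture \cite{mumford}, proved in \cite{MW}, says that the stable rational cohomology of $\mathcal{M}_g$ is the polynomial ring on the $\kappa$-classes. By \cite{looijenga}, passing to the fibered powers of the universal curve adds only the canonical classes and the diagonals.

For smooth projective families of higher dimension, rigid manifolds rule out any statement of this kind. Voisin \cite{voisindiag}, \cite{voisin} gets around this with the notion of a \emph{universally defined cycle}. Such a cycle is given on all smooth quasi-projective families and satisfies two axioms: it commutes with base change, and it is \emph{local}, that is, it commutes with restriction to Zariski open sets. She proves in \cite{voisin} that its value on a variety is a polynomial in the Chern classes. She conjectures that on powers it is a polynomial in Chern classes and diagonals.

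Locality excludes the $\kappa$-classes, and with them every construction that uses the global geometry of the fibers. The purpose of this paper is to show that it can be dropped. If one works with projective families and allows complete intersection singularities, base change alone forces a cycle to be tautological, both along the fibers and on the base.

We work over $\mathbb{C}$, and varieties need not be connected. A \emph{family of dimension $d$} is a projective quasi-smooth morphism $\pi:X\rightarrow B$ of virtual relative dimension $d$, where $B$ is a smooth quasi-projective variety and $X$ is a derived scheme, possibly empty. Thus $X$ is locally the derived zero locus of $r$ functions on a smooth $B$-scheme of relative dimension $d+r$. When $X$ is an ordinary scheme, this says that $\pi$ is a projective local complete intersection (lci) morphism. Any projective morphism between smooth equidimensional varieties is an example. We denote by $X_\circ\subset X$ the open set where $\pi$ is smooth, and by $X_\circ^{k/B}$ its $k$-th fibered power. These are smooth varieties, and $X_\circ^{0/B}=B$.

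\begin{Defi}\label{def}
A natural cycle of codimension $p$ on $k$-th powers assigns to each family $\pi:X\rightarrow B$ of dimension $d$ an element $\cZ(X)\in\CH^p(X_\circ^{k/B})$, subject to one axiom:

If $X'\rightarrow B'$ is obtained from $X\rightarrow B$ by derived base change along a morphism $B'\rightarrow B$, then $\cZ(X')$ is the pull-back of $\cZ(X)$.

For $k=0$ we speak of a natural class.
\end{Defi}

\begin{ex}{\rm
1) Let $c_\lambda$ be a monomial of weighted degree $|\lambda|$ in $c_1,c_2,\ldots$, and let $T_\pi$ be the relative tangent complex. The virtual class \cite{BF} commutes with base change, so
$$\kappa_\lambda(X)=\pi_*\big(c_\lambda(T_\pi)\cap[X]^{\rm vir}\big)\in\CH^{|\lambda|-d}(B)$$
is a natural class. For $|\lambda|=d$ we get the Chern numbers of the fibers.

2) Let $I$ be a partition of $\{1,\ldots,k\}$ into $l$ blocks, and let $\Delta_I:X_\circ^{l/B}\rightarrow X_\circ^{k/B}$ be the corresponding diagonal. For any monomials $\mu=(\mu_1,\ldots,\mu_l)$ in $c_1,\ldots,c_d$ we have the natural cycle
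$$D_{I,\mu}=\Delta_{I*}\big({\rm pr}_1^*\mu_1(T_\pi)\cdots{\rm pr}_l^*\mu_l(T_\pi)\big).$$

3) A universally defined cycle, evaluated on $X_\circ$, is a natural cycle.}
\end{ex}

Our two main results describe all natural cycles.

\begin{theo}\label{theobase}
Let $d\in\Z$ and let $a$ be a natural class with $\Q$-coefficients. For each set $\alpha$ of Chern numbers in dimension $d$, there is a unique polynomial $P_\alpha\in\Q[\kappa_\lambda:|\lambda|>d]$ such that
$$a(X)=P_\alpha(\kappa_\lambda(X))\quad\text{in }\CH(B)_\Q$$
for every family $X\rightarrow B$ whose fibers have Chern numbers $\alpha$. Moreover the group of natural classes with $\Z$-coefficients is torsion free.
\end{theo}

\begin{theo}\label{theopowers}
Let $d\geq1$ and let $\cZ$ be a natural cycle on $k$-th powers, with coefficients in $\Z$ or $\Q$. There are unique natural classes $a_{I,\mu}$ such that, for every family,
\begin{equation}\label{eqmain}
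\cZ(X)=\sum_{I,\mu}a_{I,\mu}(X)\cdot D_{I,\mu}\quad\text{in }\CH(X_\circ^{k/B}).
\end{equation}
\end{theo}

In other words, each component of the moduli stack of projective quasi-smooth schemes has as its functorial rational Chow ring the polynomial ring on the $\kappa$-classes. No stabilization is needed. Taking for $B$ a point gives the following form of Franchetta's statement.

\begin{coro}\label{coroX}
Let $\cZ$ be a natural cycle on $k$-th powers, and let $X$ be a smooth projective variety of dimension $d\geq 1$. Then $\cZ(X)\in\CH(X^k)$ is a linear combination of the cycles $D_{I,\mu}$, with coefficients that depend only on the Chern numbers of $X$.
\end{coro}

The main idea is already visible for curves. Let $P$ be the zero section of $T^*\PP^1$, let $F_0,F_\infty$ be two fibers, and consider the curve
$$\Gamma=F_0+2P+F_\infty.$$
Inside $T^*\PP^1$ the divisor $F_0+P+F_\infty$ moves to a hyperbola, so $\Gamma$ deforms to the disjoint union of a hyperbola and $P$. When $T^*\PP^1$ is deformed to an affine quadric, $\Gamma$ deforms instead to two disjoint lines. Passing through $\Gamma$ thus allows us to cut a curve at a node. The construction is $\Gm$-equivariant, so it applies in any dimension. It turns the double point relation of Levine and Pandharipande \cite{LP} into a chain of deformations over $\A^1$, and every natural cycle is constant along such a chain. This gives cobordism invariance. It also lets us move a marked point of $X$ to a separate projective space, which is what replaces locality.

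The curve $\Gamma$ is an ordinary scheme. Derived schemes are needed mainly to cancel connected components, and they can be avoided at the cost of an axiom on disjoint unions.

\begin{theo}\label{theoclassical}
(1) Let $d\geq1$. Let $\cZ$ be a cycle on $k$-th powers that is defined only for flat projective lci families, and commutes with base change. Assume that $\cZ(X\sqcup Y)$ restricts to $\cZ(X)$ on $X_\circ^{k/B}$. Then (\ref{eqmain}) holds with unique constant coefficients $a_{I,\mu}$.

(2) Let $a(X)\in\CH^p(B)_\Q$ be defined for all projective lci morphisms $X\rightarrow B$ of relative dimension $d$, with $B$ smooth quasi-projective. Assume that $a$ commutes with Tor-independent base change and that $a(X\sqcup Y)=a(X)+a(Y)$. Then there are $r_\lambda\in\Q$ such that $a(X)=\sum_{|\lambda|=d+p}r_\lambda\kappa_\lambda(X)$ whenever the total space $X$ is smooth.
\end{theo}

Example 3) is the local case of Theorem \ref{theopowers}. It gives \cite[Conjecture 1.8]{voisin}, whose uniqueness part is \cite[Theorem 3.4]{voisin}.

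\begin{coro}\label{corovoisin}
A universally defined cycle on $k$-th powers of varieties of dimension $d\geq1$ is a linear combination of the $D_{I,\mu}$ with constant coefficients. The equality holds on every smooth quasi-projective family, and also with $\Z$-coefficients.
\end{coro}

\begin{rema}{\rm
It is essential that natural cycles be defined on singular, non-reduced fibers. The theorems say nothing about a cycle given only on one moduli space of smooth varieties. In particular they do not prove the generalized Franchetta conjecture for $K3$ surfaces, and they do not reprove \cite{MW}.}
\end{rema}

The closest earlier result to Theorem \ref{theobase} is due to Ohmoto \cite{ohmoto}. He obtains universal polynomials for multi-singularity classes from Vishik's theorem on operations in algebraic cobordism \cite{vishik}, which we also use. Here cobordism invariance holds for every natural class. Cobordism of quasi-smooth schemes was introduced by Lowrey and Sch\"urg \cite{LS}, who impose the formal group law and a relation for normal crossing divisors. Annala and Yokura impose a derived double point relation instead (see \cite{AY}, \cite{annala}). We show that these relations follow from deformation over $\A^1$.

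Section \ref{secbase} contains the construction above and the proof of Theorem \ref{theobase}. Section \ref{secpowers} treats powers. Its main argument uses Section \ref{secaux} but no cobordism theory.

\section{Natural classes on the base}\label{secbase}

From now on, fibers, fibered products and zero loci are derived, and dimensions are virtual.

\subsection{An auxiliary construction}\label{secaux}

Let $T$ be a quasi-projective derived scheme. Consider projective morphisms $X\rightarrow T$ with $X$ quasi-smooth over $\mathbb{C}$ of dimension $m$. A \emph{homotopy} is a projective morphism $\mathcal{X}\rightarrow T\times\A^1$ with $\mathcal{X}$ quasi-smooth of dimension $m+1$. Let $\sim$ be the equivalence relation generated by $\mathcal{X}_0\sim\mathcal{X}_1$. The set $\cN_m(T)$ of equivalence classes is a commutative monoid under disjoint union.

When $T=B$ is smooth, the objects are families over $B$ and the homotopies are families over $B\times\A^1$. Since $\CH(B\times\A^1)=\CH(B)$, a natural class takes the same value on equivalent families.

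Let $\Gm$ act on the plane $\A^2$, with coordinates $x,y$ of weights $1,-1$, and trivially on the line $\A^1$, with coordinate $t$.

\begin{lemm}\label{lecurves}
There are lci surfaces $\cT_1,\cT_2$, flat over $\A^1$, with equivariantly projective morphisms $\cT_i\rightarrow\A^2\times\A^1$, having the following properties.

(i) The fibers of $\cT_1$ and $\cT_2$ at $t=0$ are equivariantly isomorphic over $\A^2$.

(ii) The fiber of $\cT_1$ at $t=1$ is $\{xy=1\}\sqcup\PP^1$, where $\PP^1$ lies over the origin and has homogeneous coordinates of weights $0,1$. The fiber of $\cT_2$ at $t=1$ is $\{x=0\}\sqcup\{y=0\}$.

(iii) Over $\A^2\setminus0$, we have $\cT_1=\{xy=t^2\}$ and $\cT_2=\{xy=0\}$.
\end{lemm}

\begin{proof}
Let $u,v$ be homogeneous coordinates on $\PP^1$. Let $S$ be the total space of $\cO(-2)$, with fiber coordinate $r$. Let $S'$ be the total space of $\cO(-1)^{\oplus2}$, with fiber coordinates $f,g$. Give $u,v,r,f,g$ the weights $0,1,-1,0,-1$, and set
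\begin{align*}
\cT_1&=\{r(ruv-t)=0\}\subset S\times\A^1,& x&=rv^2,\quad y=ru^2,\\
\cT_2&=\{fg=0\}\subset S',& x&=fv,\quad y=gu,\quad t=fu-gv.
\end{align*}
These are hypersurfaces in smooth threefolds, and $t$ is nonconstant on each component. Hence they are lci and flat over $\A^1$. The invariant function $z=ruv$, resp.\ $z=fu$, gives a closed embedding of $\cT_i$ in $\PP^1\times\A^2\times\A^1\times\A^1_z$. It satisfies $z^2=xy$, resp.\ $z^2-tz=xy$. This proves projectivity.

The locus $\{fu=gv\}$ in $S'$ is the subbundle $S$, embedded by $(f,g)=(rv,ru)$. This identification is equivariant and preserves $x$ and $y$. Under it, both fibers at $t=0$ become the curve $\Gamma=\{r^2uv=0\}$, which proves (i).

At $t=1$ the fibers are $\{ruv=1\}\sqcup\{r=0\}$ and $\{f=0,\,gv=-1\}\sqcup\{g=0,\,fu=1\}$. These are the curves in (ii).

Finally, $S$ minus its zero section is the cone $\{xy=z^2\}$ minus its vertex. The two components of $\cT_2$ are the blow-ups at the origin of the $(x,t)$-plane and of the $(y,t)$-plane, and they meet along their exceptional curves. This gives (iii).
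\end{proof}

\begin{prop}\label{propdp}
Let $Y\rightarrow T\times\A^1$ be a homotopy. Assume that its component $Y\rightarrow\A^1$ is a product $xy$, where $x$ and $y$ are sections of a line bundle $L$ and of $L^{-1}$. Let $Y_x$, $Y_y$ and $D$ be the zero loci of $x$, $y$ and $(x,y)$. Then
\begin{equation}\label{eqdp}
Y_1\sqcup\PP_D(\cO\oplus L)\ \sim\ Y_x\sqcup Y_y.
\end{equation}
\end{prop}

\begin{proof}
The data $(L,x,y)$ define a morphism $Y\rightarrow[\A^2/\Gm]$. Put
$$\cT_i(Y)=Y\times_{[\A^2/\Gm]}[\cT_i/\Gm].$$
The morphism $\cT_i\rightarrow\A^2$ is lci of relative dimension $0$, so $\cT_i(Y)$ is quasi-smooth of the same dimension as $Y$. It is projective over $Y\times\A^1$, hence over $T\times\A^1\times\A^1$ with coordinates $(xy,t)$. By (iii) its image lies in $\{xy(xy-t^2)=0\}$, which is finite over $T\times\A^1_t$. Thus $\cT_i(Y)\rightarrow T\times\A^1_t$ is a homotopy. By (i) the two homotopies have the same fiber at $0$, and by (ii) their fibers at $1$ are the two sides of (\ref{eqdp}).
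\end{proof}

\begin{rema}\label{remaaway}{\rm
By (iii), the part of $\cT_1(Y)$ lying over $Y\setminus D$ is the base change of $Y\setminus D$ by $t\mapsto t^2$. The corresponding part of $\cT_2(Y)$ is $(Y_0\setminus D)\times\A^1$.}
\end{rema}

\begin{lemm}\label{leinverse}
Let $N$ be the zero locus of the zero section of $\cO(-1)$ on $\PP^1$. For every $X\rightarrow T$ as above, $X^-:=X\times N$ satisfies $X\sqcup X^-\sim\emptyset$. In particular $\cN_m(T)$ is a group.
\end{lemm}

\begin{proof}
Apply Proposition \ref{propdp} over a point, with $Y=\PP^1$, $L=\cO(-1)$, $x=0$ and $y$ a nonzero linear form. Then $Y_1=\emptyset$, $Y_x=N$ and $Y_y$ is a point. The scheme $D$ is the zero locus of the function $0$ on a point. It is the fiber at $0$ of the homotopy $\{0\}\hookrightarrow\A^1$, so $D\sim\emptyset$. Hence $N\sqcup{\rm pt}\sim\PP^1\times D\sim\emptyset$. Now multiply by $X$.
\end{proof}

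\subsection{Comparison with algebraic cobordism}

Let $\Omega_*$ be the algebraic cobordism of Levine and Morel \cite{LM}, and let $\mathbb{L}_*=\Omega_*({\rm pt})$ be the Lazard ring. For $B$ smooth we write $\Omega^{-d}(B)=\Omega_{\dim B+d}(B)$. We use the following results.

\begin{itemize}
\item[(A)] \cite[Theorem 1]{LP}. For a quasi-projective scheme $T$, the group $\Omega_*(T)$ is generated by projective morphisms from smooth varieties, with disjoint union as addition. The relations equate the two sides of (\ref{eqdp}), for degenerations in which $Y$ and $Y_1$ are smooth and $Y_x,Y_y$ are smooth transverse divisors.

\item[(B)] \cite[Proposition 3.3.1]{LM}. If $i:B'\rightarrow B$ is a closed embedding of smooth quasi-projective varieties, then $\Omega_*(B)$ is generated by morphisms transverse to $i$.

\item[(C)] \cite[Theorem 3.22 and the main theorem]{LS}. Derived bordism $d\Omega_*$ is the universal oriented Borel--Moore functor of geometric type with quasi-smooth pull-backs, and the natural map $\Omega_*\rightarrow d\Omega_*$ is an isomorphism.
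\end{itemize}

A functor as in (C) has proper push-forwards, quasi-smooth pull-backs, external products and an $\mathbb{L}_*$-module structure, with the usual formal compatibilities. Its Chern operators are $c_1(L)=s^*s_*$, where $s$ is the zero section. There are two further requirements. First, the dimension, section and formal group law axioms hold on smooth varieties. Second, if $E$ is a strict normal crossing divisor in a smooth variety, possibly with multiplicities, then the fundamental class of $E$ is the divisor class $[E\rightarrow|E|]$ of \cite[Section 3.1]{LM}. The latter is defined by a universal formula in Chern operators on the smooth strata of $E$.

By (C), each $X\rightarrow T$ as in Section \ref{secaux} has a class in $\Omega_*(T)$. By homotopy invariance of $\Omega_*$, we get a homomorphism $\rho:\cN_*(T)\rightarrow\Omega_*(T)$.

\begin{prop}\label{propcob}
The map $\rho$ is an isomorphism. It commutes with pull-backs between smooth varieties.
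\end{prop}

\begin{proof}
Composition, fibered product and product preserve homotopies. They give $\cN_*$ push-forwards, quasi-smooth pull-backs and external products, which satisfy the formal compatibilities and commute with $\rho$.

By (A), Proposition \ref{propdp} and Lemma \ref{leinverse}, for every ordinary scheme $T$ there is a homomorphism $\theta:\Omega_*(T)\rightarrow\cN_*(T)$ which sends a generator to itself. It satisfies $\rho\theta={\rm id}$, and over a point it makes $\cN_*$ an $\mathbb{L}_*$-module. It commutes with push-forwards, products and smooth pull-backs. By (B) it also commutes with pull-back along closed embeddings of smooth varieties, because on transverse generators both pull-backs are given by the fibered product. Hence $\theta$ commutes with $c_1(L)=s^*s_*$ on smooth varieties. So the dimension, section and formal group law axioms pass from $\Omega_*$ to $\cN_*$. Scaling a section to zero, we also obtain:

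\begin{itemize}
\item[($*$)] On a smooth variety $F$, the class in $\cN_*(F)$ of the zero locus of any section of a line bundle lies in the image of $\theta$.
\end{itemize}

Let now $E$ be a strict normal crossing divisor in a smooth variety $U$. The divisor class of $E$ in $\cN_*$ is the image under $\theta$ of its divisor class in $\Omega_*$, and the latter is $\rho[E]$. Since $\rho\theta={\rm id}$, it suffices to show that $[E]\in\cN_*(E)$ lies in the image of $\theta$. We use induction on the sum of the multiplicities, the case $E=\emptyset$ being trivial.

Let $H$ be a reduced component of $E$. Let $M$ be the blow-up of $U\times\A^1$ along $H\times0$, with projection $q:M\rightarrow U$ and exceptional divisor $F$. The fiber $M_0$ is $U'+F$, where $U'\cong U$ and $U'\cap F=H$. The effective divisor $G=q^*E-F$ is projective over $E\times\A^1$. We have $G_1=E$ and $G\cap U'=E-H$. Proposition \ref{propdp}, applied to $G$ and the equations of $U'$ and $F$, gives
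$$[E]+[\PP_{G\cap H}(\cO\oplus L)]=[E-H]+[G\cap F]\quad\text{in }\cN_*(E).$$
The maps from $G\cap F$ to $q^*E=G+F$ through $G$ and through $F$ agree, since they are pulled back from the universal case of two transverse divisors. So the second and fourth terms are push-forwards to $E$ of zero loci of sections of line bundles on $\PP^1$-bundles over $H$. They lie in the image of $\theta$ by ($*$), and $[E-H]$ does by induction. Hence so does $[E]$.

Thus $\cN_*$ is a functor of the type considered in (C), and there is a morphism $\psi:d\Omega_*\rightarrow\cN_*$. In both theories the class of $X\rightarrow T$ is the push-forward of the pull-back of $1$ to $X$. Therefore $\psi\rho={\rm id}$, and $\rho$ is injective. It is surjective because $\Omega_*$ is generated by morphisms from smooth varieties.
\end{proof}

\subsection{Proof of Theorem \ref{theobase}}\label{secop}

By Proposition \ref{propcob}, a natural class of codimension $p$ is the same thing as a transformation of set-valued functors
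$$a:\Omega^{-d}(B)\rightarrow\CH^p(B)$$
on smooth quasi-projective varieties. Recall that $\mathbb{L}_n$ is a free abelian group, and that Chern numbers identify $\mathbb{L}_n\otimes\Q$ with $\bigoplus_{|\lambda|=n}\Q$ (see \cite{LM}). So we may view $\alpha$ as an element of $\mathbb{L}_d$. The theorem is clear for $p=0$, and we assume $p>0$. Then $a(0)=0$, since this class is pulled back from a point.

By Vishik's theorem \cite[Theorem 5.1]{vishik}, such a transformation, additive or not, is determined by its values on products of projective spaces. This holds with coefficients in $\Z$ or $\Q$, and it implies the statement on torsion. It remains to find $P_\alpha$ on these products.

Let $H_l=\Q^l$, so that $\CH^p((\PP^\infty)^l)_\Q=S^pH_l$. Let $A_l$ be the group of elements of degree $-d$ without constant term in
$$\Omega^*((\PP^\infty)^l)=\mathbb{L}[[x_1,\ldots,x_l]].$$
Define $g_l:A_l\rightarrow S^pH_l$ by $g_l(\beta)=a(\alpha+\beta)$.

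\medskip\noindent
\emph{Step 1. The map $g_l$ is polynomial in finitely many coefficients of $\beta$.}
Take $\beta_0,\ldots,\beta_{p+1}\in A_l$, and put them on separate blocks of factors of $(\PP^\infty)^{l(p+2)}$. Consider
$$\sum_{K\subset\{1,\ldots,p+1\}}(-1)^{|K|}\,a\Big(\alpha+\beta_0+\sum_{i\in K}\beta_i\Big).$$
This is a polynomial of degree $p$ in the hyperplane classes. By naturality it vanishes when the variables of any one of the last $p+1$ blocks are set to zero. So it is zero. Restricting to the diagonal, we see that the finite differences of $g_l$ of order $p+1$ vanish. Moreover $g_l(\beta)$ can be computed on $(\PP^p)^l$, so it depends only on the terms of $\beta$ of degree $\leq pl$ in the $x_i$. These form a free abelian group of finite rank, on which $g_l$ is therefore polynomial.

\medskip\noindent
\emph{Step 2. The $\kappa$-classes are coordinates on $A_l$.}
Put $m_\lambda=|\lambda|-d$. The $\kappa_\lambda$ are additive. Let $x^J$ be a monomial of degree $m$, with image $h^J\in S^mH_l$, and let $\gamma\in\mathbb{L}_{d+m}$. Then $\kappa_\lambda(\gamma x^J)=0$ if $m_\lambda<m$, and $\kappa_\lambda(\gamma x^J)=c_\lambda(\gamma)h^J$ if $m_\lambda=m$. So for every $M$ the $\kappa$-classes give a triangular isomorphism
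$$\big(A_l/(\text{terms of degree}>M)\big)\otimes\Q\ \cong\bigoplus_{1\leq m_\lambda\leq M}S^{m_\lambda}H_l.$$
By Step 1, $g_l=G_l\circ\kappa$ for a unique polynomial map $G_l:\bigoplus_\lambda S^{m_\lambda}H_l\rightarrow S^pH_l$ involving finitely many $\lambda$.

\medskip\noindent
\emph{Step 3. Conclusion.}
Every matrix with nonnegative integer entries is induced by a morphism between products of copies of $\PP^\infty$. So the $G_l$ commute with these matrices, and by Zariski density with all linear maps $H_l\rightarrow H_{l'}$. Decompose $G_l$ into multihomogeneous components and polarize. We obtain linear maps
$$S^{m_{\lambda_1}}H\otimes\cdots\otimes S^{m_{\lambda_r}}H\rightarrow S^pH$$
that are functorial in the vector space $H$. Homotheties show that they vanish unless $\sum m_{\lambda_i}=p$. A functorial map $H^{\otimes p}\rightarrow S^pH$ is determined by the image of $e_1\otimes\cdots\otimes e_p$ for $H=\Q^p$, and diagonal matrices force this image to be a multiple of $e_1\cdots e_p$. Hence each of our maps is a uniquely determined multiple of the multiplication map. These multiples give the coefficients of $P_\alpha$.

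The transformation $\xi\mapsto P_\alpha(\kappa_\lambda(\xi))$, where $\alpha$ is the class of the fiber of $\xi$, agrees with $a$ on products of projective spaces. By Vishik's theorem it agrees with $a$ everywhere. \qed

\section{Natural cycles on powers}\label{secpowers}

In this section $d\geq1$. A \emph{pointed family} is a family $X\rightarrow B$ together with sections $\sigma_1,\ldots,\sigma_k$ of $X_\circ$, which may meet. A natural cycle gives classes
$$\cZ(X,\sigma)=(\sigma_1,\ldots,\sigma_k)^*\cZ(X)\in\CH^p(B)$$
compatible with base change. Conversely, such classes define a natural cycle, by evaluation on the tautological pointed family over $X_\circ^{k/B}$. We use this description from now on. The class $\cZ(X,\sigma)$ is invariant under pointed homotopies, that is, under pointed families over $B\times\A^1$.

We argue by induction on $k$, and single out the last section. For $b\in B$ put
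$$J(b)=\{j<k:\ \sigma_j(b)=\sigma_k(b)\}.$$
A pointed family has \emph{type $J$} if $J(b)=J$ for all $b$. It has \emph{depth $\leq m$} if $|J(b)|\leq m$ for all $b$. We write $J^c=\{1,\ldots,k-1\}\setminus J$ and $T_k=\sigma_k^*T_\pi$. The letter $\nu$ denotes a monomial in $c_1,\ldots,c_d$.

\subsection{Detaching a marked point}

\begin{prop}\label{proptransfer}
Let $\cZ$ be a natural cycle on $k$-th powers and let $J\subset\{1,\ldots,k-1\}$. There are unique natural cycles $\cZ_{J,\nu}$, depending only on the sections $\sigma'=(\sigma_j)_{j\in J^c}$, such that on all pointed families of type $J$
\begin{equation}\label{eqtype}
\cZ(X,\sigma)=\sum_\nu\nu(T_k)\,\cZ_{J,\nu}(X,\sigma').
\end{equation}
If $\cZ$ vanishes on all pointed families of depth $\leq|J|-1$, then $\cZ_{J,\nu}=0$ unless $c_d^{|J|}$ divides $\nu$.
\end{prop}

\begin{proof}
For a vector bundle $V$ of rank $d$ on $B$, let $P_V=\PP(V\oplus\cO)$ be its projective completion. Its zero section $o$ has normal bundle $V$. Put $Q_V=P_V\sqcup P_V^-$. Given $(X,\sigma')$ and $V$, mark $X\sqcup Q_V$ by $\sigma'$ and by $\sigma_j=o$ for $j\in J\cup\{k\}$. This is a pointed family of type $J$. Let $\Phi(X,\sigma';V)$ be the value of $\cZ$ on it.

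We expand $\Phi$ in the Chern classes of $V$ by Totaro's method \cite{totaro}. Let ${\rm Gr}={\rm Gr}(d,M)$ with $M\geq p+d$. In degrees $\leq p$, the ring $\CH(B\times{\rm Gr})$ is the polynomial ring $\CH(B)[c_1,\ldots,c_d]$. So for the tautological subbundle $V$ on $B\times{\rm Gr}$ we can write uniquely
\begin{equation}\label{eqPhi}
\Phi(X,\sigma';V)=\sum_\nu\nu(V)\,\cZ_{J,\nu}(X,\sigma').
\end{equation}
The coefficients commute with base change, so they are natural cycles. Formula (\ref{eqPhi}) then holds for any $V$ on $B$. Indeed, $V$ comes from ${\rm Gr}$ after pull-back to the bundle of injective maps $V\rightarrow\cO^M$. This bundle is the complement of a subset of codimension $>p$ in a vector bundle, so the pull-back is injective on $\CH^p$.

Let now $(X,\sigma)$ have type $J$, and take $V=T_k$. Let $Y$ be the blow-up of $X\times\A^1$ along $\sigma_k(B)\times0$; the center lies in the smooth locus. Then $Y_1=X$, and $Y_0$ is the union of $\widetilde X={\rm Bl}_{\sigma_k(B)}X$ and $P_V$ along $D=\PP(V)$. The strict transforms of the sections lie in the smooth locus of $Y\rightarrow B\times\A^1$ and avoid $D$. At $t=0$, those indexed by $J^c$ lie on $\widetilde X$ and the others equal $o$. By Remark \ref{remaaway}, the homotopies of Proposition \ref{propdp} are pointed homotopies. Writing $C$ for the $\PP^1$-bundle over $D$ in (\ref{eqdp}), we get
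$$(X,\sigma)\sqcup C\ \sim\ (\widetilde X,\sigma')\sqcup(P_V,o).$$
Forgetting the sections indexed by $J\cup\{k\}$, we also get
$$(X,\sigma')\sqcup C\ \sim\ (\widetilde X,\sigma')\sqcup P_V.$$
By Lemma \ref{leinverse}, unmarked summands can be moved from one side to the other. Hence
$$(X,\sigma)\ \sim\ (X,\sigma')\sqcup(P_V,o)\sqcup P_V^-.$$
So $\cZ(X,\sigma)=\Phi(X,\sigma';T_k)$, which is (\ref{eqtype}).

For uniqueness, apply any formula of the form (\ref{eqtype}) to $X\sqcup Q_V$ over $B\times{\rm Gr}$. As an unmarked family, $Q_V\sim\emptyset$. So the coefficients take the same value on $(X\sqcup Q_V,\sigma')$ as on $(X,\sigma')$, and they must be those of (\ref{eqPhi}).

For the last statement let $m=|J|$, and pull back $X\sqcup Q_V$ to the total space of $V^{\oplus m}$. Keep $\sigma'$ and $\sigma_k=o$, but take for the $\sigma_j$, $j\in J$, the $m$ tautological sections of $V\subset P_V$. Away from the zero section $i$, this family has depth $\leq m-1$. By the localization sequence, the value of $\cZ$ on it has the form $i_*z$. Restricting to the zero section gives $\Phi(X,\sigma';V)=c_d(V)^mz$. We conclude by applying this over $B\times{\rm Gr}$.
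\end{proof}

\subsection{Collisions of marked points}

A cycle can vanish on each stratum of a stratification without being zero. As in the argument of Atiyah and Bott \cite{AB}, this cannot happen if the Euler classes of the normal bundles are not zero divisors. We reach that situation by twisting the deformation to the normal cone by a line bundle.

\begin{prop}\label{propinj}
If a natural cycle $\cZ$ vanishes on all pointed families of type $J$ with $|J|\leq m$, then it vanishes on all pointed families of depth $\leq m$.
\end{prop}

\begin{proof}
For $m=0$ there is nothing to prove. By induction we may assume that $\cZ$ vanishes in depth $\leq m-1$. Let $(X,\sigma)$ have depth $\leq m$.

Let $\Lambda$ be the total space of $\cO(1)$ over $\PP^p$, with zero section $\Lambda_0$. Put $h=[\Lambda_0]$. Let $Y\rightarrow B\times\Lambda$ be the blow-up of $X\times\Lambda$ along $\sigma_k(B)\times\Lambda_0$. The strict transform of $\sigma_k(B)\times\Lambda$ is a section $\tau$ of $Y_\circ$, with normal bundle $T_k(-\Lambda_0)$. Let
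$$W\subset Y_\circ^{(k-1)/(B\times\Lambda)}$$
be the open set of points $(y_1,\ldots,y_{k-1})$ such that at most $m$ of the $y_j$ lie on $\tau$. The pull-back of $Y$ to $W$ has the sections $y_1,\ldots,y_{k-1},\tau$. Let $\zeta\in\CH^p(W)$ be the value of $\cZ$ on this pointed family.

For $|J|=m$, let $i_J:W_J\hookrightarrow W$ be the locus where $y_j$ lies on $\tau$ for all $j\in J$. The $W_J$ are closed, smooth and pairwise disjoint. Their normal bundles have Euler class
$$e=c_d(T_k(-\Lambda_0))^m.$$
Outside the $W_J$ the depth is $\leq m-1$, so $\zeta=\sum_Ji_{J*}z_J$ with $z_J\in\CH^{p-dm}(W_J)$. Over $W_J$ the family has type $J$, so $e\cdot z_J=i_J^*\zeta=0$.

Let $U_J\subset W_J$ be the open set where the $y_j$, $j\in J^c$, lie outside the exceptional divisor. Then
$$U_J=R\times\Lambda,\qquad R=(X_\circ\setminus\sigma_k(B))^{(k-1-m)/B},$$
and so $\CH(U_J)=\CH(R)[h]/(h^{p+1})$. Up to sign, $e$ is a monic polynomial of degree $dm$ in $h$. Multiplication by $e$ is therefore injective on $\CH^{p-dm}(U_J)$, and $z_J$ vanishes on $U_J$.

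The complement $W_J\setminus U_J$ lies over $\Lambda_0$. Hence $\zeta$ vanishes on the fiber of $W$ over any point of $\Lambda\setminus\Lambda_0$. The sections $\sigma_1,\ldots,\sigma_{k-1}$ map $B$ into this fiber, and the pull-back of $\zeta$ is $\cZ(X,\sigma)$. So $\cZ(X,\sigma)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{theopowers}}\label{secproof}

For $J\subset\{1,\ldots,k-1\}$, consider the natural cycle
$$\delta_J=\prod_{j\in J}(\sigma_j,\sigma_k)^*[\Delta],$$
where $\Delta$ is the diagonal of $X_\circ^{2/B}$. On a pointed family of type $J'$, it vanishes unless $J\subset J'$. For $J'=J$ it equals $c_d(T_k)^{|J|}$. We claim that $\cZ$ can be written uniquely as
\begin{equation}\label{eqstep}
\cZ=\sum_{J,\nu}\delta_J\cdot\nu(T_k)\cdot\cZ'_{J,\nu},
\end{equation}
where $\cZ'_{J,\nu}$ is a natural cycle depending only on the sections indexed by $J^c$.

Suppose that $\cZ$ vanishes in depth $\leq m-1$, an empty condition when $m=0$. By Proposition \ref{proptransfer}, for each $J$ with $|J|=m$ there are natural cycles $\cZ'_{J,\nu}$ such that
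$$\cZ=c_d(T_k)^m\sum_\nu\nu(T_k)\,\cZ'_{J,\nu}$$
on families of type $J$. Then $\cZ-\sum_{|J|=m}\sum_\nu\delta_J\,\nu(T_k)\,\cZ'_{J,\nu}$ vanishes on all types of cardinality $\leq m$. By Proposition \ref{propinj} it vanishes in depth $\leq m$. Every pointed family has depth $\leq k-1$, so after the steps $m=0,\ldots,k-1$ we obtain (\ref{eqstep}).

For uniqueness, suppose that the right side of (\ref{eqstep}) is zero, and let $J$ be minimal such that some $\cZ'_{J,\nu}$ is nonzero. On families of type $J$ we get $c_d(T_k)^{|J|}\sum_\nu\nu(T_k)\cZ'_{J,\nu}=0$. This contradicts the uniqueness in Proposition \ref{proptransfer}, and the claim is proved.

A partition of $\{1,\ldots,k\}$ consists of a block $J\cup\{k\}$ and a partition of $J^c$. Correspondingly, each $D_{I,\mu}$ is in a unique way the product of some $\delta_J\,\nu(T_k)$ and a cycle $D_{I',\mu'}$ in the sections indexed by $J^c$. The theorem follows from (\ref{eqstep}) by induction on $k$, the case $k=0$ being trivial. \qed

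\medskip
Corollary \ref{coroX} follows by taking for $B$ a point. Only the coefficients $a_{I,\mu}$ of codimension $0$ survive, and by Theorem \ref{theobase} they depend only on the Chern numbers.

\subsection{Application to ordinary schemes}

We say that $\cZ$ \emph{ignores unmarked components} if $\cZ(X\sqcup Y,\sigma)=\cZ(X,\sigma)$ whenever all the sections lie in $X$. The cycles $\delta_J\,\nu(T_k)$ have this property. If $\cZ$ has it, then so do the cycles $\cZ_{J,\nu}$ defined by (\ref{eqPhi}). Following the proof in Section \ref{secproof}, we see that the coefficients $a_{I,\mu}$ have it too. Then $a_{I,\mu}(X)=a_{I,\mu}(\emptyset)$ is pulled back from a point, so it is a constant.

\begin{proof}[Proof of Corollary \ref{corovoisin}]
Let $\cZ$ be universally defined, of pure codimension. By its two axioms, $X\mapsto\cZ(X_\circ)$ is a natural cycle which ignores unmarked components. So it satisfies (\ref{eqmain}) with constant coefficients. Let $U\rightarrow B$ be a smooth quasi-projective family. By resolution of singularities, $U$ is a dense open set of a smooth variety $X$ that is projective over $B$. Then $U\subset X_\circ$, and by locality we may restrict (\ref{eqmain}) to $U^{k/B}$.
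\end{proof}

\begin{proof}[Proof of Theorem \ref{theoclassical}]
(1) We repeat the proof of Theorem \ref{theopowers}, using only flat lci families and only cycles which ignore unmarked components. Lemma \ref{leinverse} served to cancel unmarked summands and is no longer needed, so we take $Q_V=P_V$.

All the families that occur are flat and lci. This is clear for the blow-ups $Y$ in Propositions \ref{proptransfer} and \ref{propinj}. For the homotopies $\cT_i(Y)$ in Proposition \ref{proptransfer}, it holds away from $D$ by Remark \ref{remaaway}. Near $D$ the morphism $Y\rightarrow B\times[\A^2/\Gm]$ is smooth, so it holds there because $\cT_i$ is flat and lci over $\A^1$. We obtain (\ref{eqmain}) with unique coefficients, which are constant as above.

(2) Let $Y$ be a degeneration as in (A), with $T=B$. The morphism $Y\rightarrow[\A^2/\Gm]$ is smooth near $D$. Together with Remark \ref{remaaway}, this shows that the $\cT_i(Y)$ and their fibers at $0$ and $1$ are ordinary lci schemes. So restriction to these fibers is a Tor-independent base change, and $a$ takes the same value on the two sides of (\ref{eqdp}).

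By additivity and (A), $a$ defines a homomorphism $\Omega^{-d}(B)\rightarrow\CH^p(B)_\Q$. It commutes with smooth pull-backs, and by (B) with pull-backs along closed embeddings, hence with all pull-backs. If $p=0$, it is given by a linear form on $\mathbb{L}_d$, that is, by a combination of Chern numbers. If $p>0$, Section \ref{secop} gives polynomials $P_\alpha$. Since $a$ is additive and vanishes on constant families, $P_\alpha=P_0$ for all $\alpha$. The maps $G_l$ of Step 2 are then additive, so $P_0$ is linear.
\end{proof}

\end{document}
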